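# The frozen state of zero-temperature Glauber dynamics on the honeycomb lattice has percolation threshold 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study continuous-time zero-temperature Glauber dynamics for the Ising ferromagnet on the honeycomb lattice, started from independent spins with plus-density $p$. We prove that the limiting configuration has an infinite plus cluster if and only if $p>1/2$, as predicted by Howard and Newman. We also prove exponential decay below $1/2$, the box-crossing property at $1/2$, and exponentially fast convergence of the finite-time thresholds to $1/2$. A main step is a proof, for every $p$, of the exponential fixation and barbell conjectures of Camia, Newman and Sidoravicius.

## 1. Introduction

### The model

Let $\mathbb T$ be the triangular lattice with vertex set $\mathbb Z+e^{i\pi/3}\mathbb Z$. A *site* is a closed triangular face of $\mathbb T$, and two sites are neighbours if they share an edge. This graph is the honeycomb lattice $\mathbb H$. The six sites around a vertex of $\mathbb T$ form a *hexagon*. Write $\Lambda_r(x)$ for the ball of radius $r$ in the graph distance $d$. Fix a site $o$ containing the origin, and put $\Lambda_r=\Lambda_r(o)$.

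Under $\mathbb P_p$, the initial spins $\sigma_0(x)\in\{+,-\}$ are independent and equal $+$ with probability $p$. Each site has an independent rate-one Poisson clock. When it rings, the site adopts the majority spin of its three neighbours. The limit $\sigma_\infty=\lim_t\sigma_t$ exists almost surely [NNS].

For $n\ge1$, let $\theta_n(p)$ be the probability that a plus path of $\sigma_\infty$ joins $o$ to distance $n$. Set $\theta_0=1$ and $\theta=\lim_n\theta_n$. For $t\in[0,\infty]$, let
$$p_c(t)=\inf\{p:\ \mathbb P_p(\sigma_t\text{ has an infinite plus cluster})>0\}.$$
Thus $p_c(0)\approx0.697$ is the site percolation threshold of $\mathbb H$.

### Previous results

Howard and Newman [HN] proved that the mean cluster size of $\sigma_\infty$ is infinite at $p=1/2$. Their simulations led to the prediction $p_c(\infty)=1/2$; see also [CNS, Remark 2.1].

Camia, Newman and Sidoravicius [CNS] proved that there is no percolation at $p=1/2$, for any $t\in[0,\infty]$. Their enhancement argument gives percolation for $p>\bar p$, where $\bar p<p_c(0)$ is not explicit. To my knowledge, the best previous bounds were therefore
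$$1/2\le p_c(\infty)<p_c(0)\approx 0.697.$$

A *barbell* is a cycle, or two disjoint cycles joined by a path. Let $B$ be the least diameter of a monochromatic barbell of $\sigma_\infty$ containing $o$. For $\max(p,1-p)>\bar p$, [CNS] shows that $B$ has an exponential tail and that $o$ flips after time $t$ with probability at most $e^{-c\sqrt t}$. It conjectures exponential bounds for both quantities at every $p$. The conjecture on flips goes back to Newman and Stein [NS].

More is known for related models. For the synchronous dynamics that alternates between the two sublattices, the threshold $1/2$ and exponential fixation follow from a reduction to independent percolation [CNS, CN]. For planar spin systems at a *fixed finite time*, absence of critical percolation and sharp thresholds are proved in [AB, AlB, AABT]. The estimates in those papers depend on time and do not reach $\sigma_\infty$.

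### New results

Call the union of the plus triangles *black* and the union of the minus triangles *white*. Throughout, $c$ and $C$ are positive absolute constants. In particular, they do not depend on $p$.

**Theorem 1.** We have $p_c(\infty)=1/2$. More precisely, there are $\eta\in(0,1]$ and $\kappa<\infty$ such that the following hold.

(a) If $p<1/2$, then $\theta_n(p)\le\exp\big(-c(\tfrac12-p)^\kappa n\big)$.

(b) We have $c/n\le\theta_n(1/2)\le Cn^{-\eta}$. For each $\lambda\ge1$ there is $c_\lambda>0$ such that, for all large $n$ and every rectangle with side lengths in $[n,\lambda n]$, the $\mathbb P_{1/2}$-probability of a black crossing in $\sigma_\infty$ between two given opposite sides lies in $[c_\lambda,1-c_\lambda]$.

(c) If $p>1/2$, then $\sigma_\infty$ almost surely has a unique infinite plus cluster, and
$$c(p-\tfrac12)^{4\kappa}\le\theta(p)\le C(p-\tfrac12)^{\eta/3}.$$

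**Theorem 2.** For all $t\ge0$, we have $\frac12\le p_c(t)\le\frac12+Ce^{-ct}$.

**Theorem 3.** For all $p\in[0,1]$ and $t,r\ge0$,
$$\mathbb P_p(o\text{ flips after time }t)\le e^{-ct},\qquad \mathbb P_p(B>r)\le Ce^{-cr}.$$

Howard and Newman also found numerically that the critical exponents are those of independent percolation. We do not determine the exponents.

### Method

We start from the work of Amir and Baldasso [AB] on majority dynamics on $\mathbb Z^2$. They use the fact that a monochromatic path can be destroyed only from its ends. They combine it with light-cone decoupling, positive association, Russo–Seymour–Welsh (RSW) theory and a finite-size criterion. They mention the fixation conjecture but do not consider the threshold problem solved here. (Their question about percolation on the "hexagonal lattice" concerns spins on its faces, a different model.)

The new step is to apply the persistence of paths to the *disagreements between two coupled processes*. If we plant plus hexagons, every spin that changes as a result is joined by a plus path to a planted hexagon. A plus cluster without cycles is therefore unaffected by the planting. The hexagons can then serve as a ghost field, as in [AiB]. This gives Theorem 3 and a decoupling estimate at $t=\infty$.

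Our RSW argument adapts ideas of Tassion [T] and Köhler-Schindler and Tassion [KST]. We give it in full because $\mathbb H$ has no quarter-turn symmetry. The sharp-threshold argument follows Duminil-Copin, Raoufi and Tassion [DRT].

## 2. Basic facts

The *data* at a site are its initial spin and its clock. Trajectories are right-continuous. Almost surely, no two clocks ring together and every clock rings infinitely often.

**Light cone.** A *backward chain of length $k$ from $(x,t)$* is a walk $x=x_0,\dots,x_k$ together with times $t\ge s_0>\dots>s_{k-1}>0$, where $s_i$ is a ring of $x_i$. The expected number of such chains is $(3t)^k/k!$. Hence
$$\mathbb P_p(\text{there is a backward chain of length $k$ from }(x,t))\le e^{-k}\qquad(k\ge25t).\tag{1}$$
The clocks in $\Lambda_k(x)$ determine whether such a chain exists. If none exists, the data in $\Lambda_k(x)$ determine the trajectory of $x$ up to time $t$. This constructs the process for all initial configurations simultaneously.

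**Monotonicity and association.** For fixed clocks, $\sigma_t$ is increasing in $\sigma_0$. Its law is invariant under the symmetries of $\mathbb T$, and reversing all spins replaces $p$ by $1-p$.

Harris's theorem [H] says that attractive single-spin dynamics preserve positive association; see [CNS, proof of Proposition 2.1] for this model. Letting $t\to\infty$ gives the FKG inequality: increasing events depending on finitely many spins of $\sigma_\infty$ are positively correlated.

**Persistence.** We repeatedly use the following fact.

> **(P)** Let $F$ be finite. Suppose that all sites of $F\cup A$ have the same spin at time $s$, and each site of $F$ has at least two neighbours in $F\cup A$. If no site of $A$ flips during $(s,t]$, then no site of $F$ does.

Indeed, the first site of $F$ to flip would have two agreeing neighbours. In particular, monochromatic barbells never change, and a monochromatic self-avoiding path persists as long as both endpoints keep their spin.

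For a vertex $u$ of $\mathbb T$, let $N_u(t)\in\{0,2,4,6\}$ be the number of sign changes around its hexagon at time $t$. Call $u$, or its hexagon, *tangled* if $N_u\ge4$. Part (i) below is a version of the energy argument in [CNS, Proposition 2.3].

**Lemma 4.**

(i) Each $N_u$ is non-increasing, and each site flips at most nine times.

(ii) $\mathbb P_p(u\text{ is tangled at time }t)\le2e^{-2t}$. In particular, $\sigma_\infty$ has no tangled vertex.

(iii) If no hexagon containing $x$ is tangled at time $s$, then $x$ flips at most once after time $s$.

*Proof.* A site about to flip disagrees with at least two neighbours. It therefore disagrees with at least one neighbour on each of its three hexagons, so no $N_u$ increases. On some hexagon it disagrees with both neighbours, and there $N_u$ drops by $2$. This proves (i).

Under the hypothesis of (iii), that hexagon becomes monochromatic and never changes again. This proves (iii).

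If $N_u=4$, at least two of the four runs around the hexagon have length one. If $N_u=6$, all six do. A ring at such a site lowers $N_u$ by $2$. Thus $g=(N_u-2)^+$ satisfies $\frac{d}{dt}\mathbb E g\le-2\mathbb E g$, so $\mathbb Eg\le4e^{-2t}$. This proves (ii). ∎

## 3. Large monochromatic trees are rare

For a neighbour $y$ of $o$, let $K_r(y,t)$ be the component of $y$ in the subgraph induced by
$$\{x\in\Lambda_r\setminus\{o\}:\ \sigma_t(x)=\sigma_t(y)\}.$$

**Lemma 5.** For all $p$, all $t\ge0$, and all integers $n\ge1$ and $r\ge\max(25t,3)$,
$$\mathbb P_p\big(|K_r(y,t)|\ge n\text{ and }K_{3r}(y,t)\text{ is a tree}\big)\le C(1+t)^9e^{-cn}+Cr^2e^{-r}.$$

*Proof.* By spin reversal, it suffices to bound the part of the event on which $\sigma_t(y)=+$.

Properly three-colour the vertices of $\mathbb T$. The hexagons around the vertices of one colour partition the sites. Call these hexagons *blocks*. Each block is adjacent to six others.

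Suppose first that $p\le1/300$. A block that starts all minus stays all minus. So the event requires a connected set of $k=\lceil n/6\rceil$ blocks, containing the block of $y$, none of which starts all minus. There are at most $(6e)^k$ connected sets to consider. The probability is therefore at most $(6e)^k(6p)^k\le e^{-k}$.

From now on let $p>1/300$.

*Step 1: planting hexagons.* Independently declare each block other than the block of $o$ to be a *seed* with probability $p^6$. Independently of the seeds and clocks, sample a configuration $\tau_0$ with independent blocks as follows.

- On the block of $o$, use the Bernoulli($p$) product law.
- On every other block, use that law conditioned not to be all plus. If $p=1$, use any fixed configuration instead.

Let $\sigma_0$ be plus on the seeds and equal to $\tau_0$ elsewhere. Then $\sigma_0$ has the correct law, and the seeds remain plus in $\sigma$ forever.

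Let $Z$ be the set of right-continuous functions $[0,t]\to\{+,-\}$ with at most nine jumps, all at rings of $o$. If $o$ rings $N$ times by time $t$, then $|Z|\le2(N+1)^9$. Hence
$$\mathbb E|Z|\le C(1+t)^9.$$
For $\zeta\in Z$, let $\tau^\zeta$ be the process started from $\tau_0$, with the same clocks as $\sigma$, but with $o$ forced to follow $\zeta$. Let $K^\zeta$ be the plus component of $y$ in $\Lambda_r\setminus\{o\}$ for $\tau^\zeta_t$; it is empty if $y$ is minus. The family $(K^\zeta)_{\zeta\in Z}$ is independent of the seeds.

By Lemma 4, the trajectory $\zeta^*$ of $o$ in $\sigma$ belongs to $Z$. Write $\tau=\tau^{\zeta^*}$. On $[0,t]$ we have $\tau\le\sigma$ by monotonicity, and the two processes agree at $o$.

*Step 2: disagreements are attached to seeds.* Suppose that $\sigma_t(x)\ne\tau_t(x)$. We claim that a plus path of $\sigma_t$ joins $x$ to a seed, avoids $o$, and uses only sites of one backward chain from $(x,t)$.

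Set $x_0=x$ and $s_{-1}=t$. Suppose that the processes disagree at $x_i$ at time $s_{i-1}$. If $x_i$ has not rung by that time, stop. Otherwise let $s_i$ be its last ring up to that time. The two majorities at that ring differ, so the processes disagree at some neighbour $x_{i+1}$ at time $s_i$.

By (1), this procedure stops at some $x_k$. The processes disagree at $x_k$ at time zero, so $x_k$ lies in a seed. No $x_i$ equals $o$. For $i<k$, the site $x_i$ is plus in $\sigma$ throughout $[s_i,s_{i-1}]$.

We show by downward induction that, at time $s_{i-1}$, a self-avoiding plus path of $\sigma$ inside $\{x_i,\dots,x_k\}$ joins $x_i$ to $x_k$. This is trivial for $i=k$. Suppose it holds for $i+1$. Since $x_i$ is plus at time $s_i$ and adjacent to $x_{i+1}$, there is such a path from $x_i$ to $x_k$ at time $s_i$. Both endpoints stay plus until time $s_{i-1}$, so the path persists by (P). The case $i=0$ is the claim.

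*Step 3: conclusion.* By (1), outside an event of probability $Cr^2e^{-r}$, there is no backward chain of length $r$ from $(x,t)$ for any $x\in\Lambda_r$. Assume this, and suppose that $K_{3r}(y,t)$ is a plus tree.

Suppose that $\sigma_t$ and $\tau_t$ disagreed somewhere on $K_r(y,t)$. The path from Step 2 and the whole seed at its end would lie in $\Lambda_{3r}\setminus\{o\}$. Then $K_{3r}(y,t)$ would contain a hexagon, which is impossible.

So $\tau_t$ is plus on $K_r(y,t)$. Since $\tau_t\le\sigma_t$, it follows that $K_r(y,t)=K^{\zeta^*}$. This set meets no seed, again because $K_{3r}(y,t)$ is a tree.

It remains to bound the probability that some $K^\zeta$ has at least $n$ sites and meets no seed. A set of $n$ sites meets at least $n/6-1$ blocks other than that of $o$. Conditioning on $\tau_0$ and the clocks, we obtain the bound
$$\mathbb E|Z|\,(1-300^{-6})^{n/6-1}\le C(1+t)^9e^{-cn}.\qquad∎$$

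## 4. Proof of Theorem 3

### Late flips

Let $t\ge1$, and set $s=t/2$, $n=\lceil t/10\rceil$ and $r=\lceil25t\rceil$. Consider three events.

- $E_1$: no hexagon meeting $\Lambda_n$ is tangled at time $s$.
- $E_2$: there is no neighbour $y$ of $o$ such that $|K_r(y,s)|\ge n$ and $K_{3r}(y,s)$ is a tree.
- $E_3$: for every self-avoiding path $o=x_0,\dots,x_k$ with $k<n$, if we start at time $s$ and wait successively for rings at $x_k,\dots,x_0$, we finish by time $t$.

By Lemmas 4 and 5, $E_1$ and $E_2$ fail with probability at most $Ce^{-ct}$. A sum of $k+1$ independent mean-one exponentials exceeds $t/2$ with probability at most $2^{k+1}e^{-t/4}$. Therefore
$$\mathbb P_p(E_3^c)\le\sum_{k<n}3^k2^{k+1}e^{-t/4}\le6^ne^{-t/4}\le Ce^{-ct}.$$

Suppose that all three events hold and that $x_0=o$ flips at a time $T_0>t$, say from plus to minus. By $E_1$ and Lemma 4(iii), each site of $\Lambda_n$ flips at most once after time $s$.

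We trace the cause of this flip. Suppose that $i<n$ and that $x_i$ flips from plus to minus at time $T_i>s$. Let $u_i\in[s,T_i)$ be the earliest time such that $x_i$ has at least two minus neighbours throughout $[u_i,T_i)$. Then $T_i$ is the first ring of $x_i$ after $u_i$. If $u_i=s$, stop. Otherwise some neighbour $x_{i+1}$ flips from plus to minus at time $T_{i+1}=u_i$.

The times $T_i$ strictly decrease. Since each site flips only once after $s$, the sites $x_i$ are distinct and are all plus at time $s$.

Stopping at an index $k<n$ would contradict $E_3$. Hence $x_1,\dots,x_n$ exist and lie in $K_r(x_1,s)$. By $E_2$, the graph $K_{3r}(x_1,s)$ contains a cycle.

Let $F$ consist of this cycle and a shortest path in $K_{3r}(x_1,s)$ from $x_1$ to it. By (P) with $A=\{o\}$, no site of $F$ flips during $(s,T_0)$. This contradicts the flip of $x_1$ at time $T_1$.

Thus $o$ flips after time $t$ with probability at most $Ce^{-ct}$. This probability is also at most $31/32$, because a given hexagon containing $o$ starts monochromatic with probability at least $1/32$. Decreasing $c$ therefore removes the prefactor.

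### Barbells

Let $r\ge3$ be an integer and set $t=r/25$. By the first part and Lemma 5, both of the following hold with probability at least $1-Ce^{-cr}$:

- $\sigma_t=\sigma_\infty$ on $\Lambda_{3r}$;
- there is no neighbour $y$ of $o$ such that $|K_r(y,t)|\ge r$ and $K_{3r}(y,t)$ is a tree.

In $\sigma_\infty$, every site has at least two agreeing neighbours. Let $y,y'$ be two such neighbours of $o$. If $K_{3r}(y,t)$ or $K_{3r}(y',t)$ contains two neighbours of $o$, then $o$ lies on a monochromatic cycle in $\Lambda_{3r}$.

Otherwise these two components are disjoint, and we claim that each contains a cycle. Take a monochromatic non-backtracking walk $o,w_1=y,w_2,\dots,w_r$ in $\sigma_\infty$. Suppose that $K_{3r}(y,t)$ is a tree. Then the walk cannot revisit a site of this tree before returning to $o$, and it can return to $o$ only through $y$. So $w_1,\dots,w_r$ are distinct sites of $K_r(y,t)$, a contradiction. The same argument applies to $y'$.

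In either case, $o$ lies in a barbell in $\Lambda_{3r}$ that is already monochromatic at time $t$. This proves Theorem 3. ∎

### Local determination of the final state

**Corollary 6.** There are random radii $\rho_x$ with $\mathbb P_p(\rho_x>R)\le Ce^{-cR}$ and the following property. The data in $\Lambda_R(x)$ determine whether $\rho_x\le R$, and on that event they determine $\sigma_\infty(x)$.

*Proof.* For $r\ge3$ and $t=r/25$, let $G_r(x)$ be the event that:

- there is no backward chain of length $r$ from $(z,t)$ for any $z\in\Lambda_{3r}(x)$; and
- $x$ lies in a monochromatic barbell of $\sigma_t$ inside $\Lambda_{3r}(x)$.

The data in $\Lambda_{4r}(x)$ determine $G_r(x)$. On this event they also determine $\sigma_\infty(x)$, by (P). By (1) and the preceding proof, $\mathbb P_p(G_r(x)^c)\le Ce^{-cr}$. Take $\rho_x=\min\{4r:G_r(x)\text{ occurs}\}$. ∎

Consequently, if an event $A$ depends on $\sigma_\infty$ only on a finite set $F$, then there is an event $A'$, determined by the data within distance $R$ of $F$, such that
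$$\mathbb P_p(A\triangle A')\le C|F|e^{-cR}\qquad\text{for all }p.\tag{2}$$

## 5. Crossing estimates: proof of Theorem 1(b)

In this section $\mathbb P=\mathbb P_{1/2}$, and colours refer to $\sigma_\infty$ unless stated otherwise. Black and white paths are continuous paths in the corresponding closed sets. A *circuit* is a closed path with nonzero winding number around the origin.

### Planar preliminaries

We use the standard duality for two closed polygonal sets covering a parallelogram. If its boundary is divided into four consecutive arcs, then either a black path inside it joins the first and third arcs, or a white path inside it joins the second and fourth.

We also need to pass from continuous paths to paths of $\mathbb H$.

> **(G)** In any configuration, if a black path $\gamma$ contains no tangled vertex, then the plus sites meeting $\gamma$ form a connected subgraph of $\mathbb H$. The same holds for white paths and minus sites.

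Indeed, two plus triangles sharing a point of $\gamma$ either are neighbours or share a vertex $u\in\gamma$. In the second case the plus triangles around $u$ form an arc, and all of them meet $\gamma$. Connectedness of $\gamma$ now gives (G).

By Lemma 4, (G) applies to all black and white paths in $\sigma_\infty$. A plus path of sites, drawn through the centres of its triangles, avoids the white set. Hence a white circuit in $\{a+1\le|z|\le b-1\}$ excludes a black path from $\{|z|\le a\}$ to $\{|z|\ge b\}$. The same holds with the colours exchanged.

For integers $n\ge1$, define two events:

- $O(n)$: there is a black circuit in $\{20n\le|z|\le110n\}$;
- $V(n)$: there is a vertical black crossing of $[-10n,10n]\times[0,300n]$.

A lattice translate of $V(n)$ gives a vertical crossing of $[20n,40n]\times[-100n,100n]$. Lengthwise crossings of this rectangle and of its rotations by $\pm2\pi/3$ meet pairwise and contain a circuit. By FKG,
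$$\mathbb P(O(n))\ge\mathbb P(V(n))^3.\tag{3}$$

If $n_{i+1}\ge8n_i$ for all $i$, then
$$\mathbb P\Big(\bigcap_{i=1}^kO(n_i)^c\Big)\le\prod_{i=1}^k\mathbb P(O(n_i)^c)+Ce^{-cn_1}.\tag{4}$$
To see this, apply (2) to $O(n_i)$ with $R=n_i$. The approximating events use sites with centres in the disjoint annuli $\{18n_i\le|z|\le112n_i\}$, so they are independent.

### Crossings and arches

Let $Q_n=[-5n,5n]\times[0,\sqrt3n]$. Reflections in its two midlines, and translations by $\mathbb Z\times\sqrt3\mathbb Z$, are symmetries of $\mathbb T$. Define:

- $I(a,n)$: a black path in $Q_n$ joins $[-a,a]\times\{0\}$ to $[-a,a]\times\{\sqrt3n\}$;
- $U(a,n)$: a black path in $Q_n$ joins $[-5n,-a]\times\{0\}$ to $[a,5n]\times\{0\}$.

We call a path of the second kind an *arch over* $[-a,a]$.

Consider the rhombus with vertices $(-2n,0)$, $(0,0)$, $(n,\sqrt3n)$ and $(-n,\sqrt3n)$. Reflection in its short diagonal is a lattice symmetry that exchanges its two pairs of opposite sides. By duality and colour symmetry, it has a vertical black crossing with probability at least $1/2$. Hence
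$$\alpha_n:=\min\{a\in\mathbb Z:\ a\ge2,\ \mathbb P(I(a,n))\ge1/2\}\le2n.$$

**Lemma 7.** $\mathbb P(U(\alpha_n-1,n))\ge2^{-10}$.

*Proof.* If $\alpha_n=2$, it suffices that the two triangles standing on the segment $[-1,1]$ are plus. This has probability at least $1/4$.

Otherwise put $a=\alpha_n-1$, so that $\mathbb P(I(a,n))<1/2$. By duality and colour symmetry, with probability at least $1/2$ a black path in $Q_n$ joins $\partial Q_n\cap\{\operatorname{Re}z\le-a\}$ to $\partial Q_n\cap\{\operatorname{Re}z\ge a\}$.

Each of the rectangles $[-5n,-2n]\times[0,\sqrt3n]$ and $[2n,5n]\times[0,\sqrt3n]$ contains a translate of the rhombus. By FKG, with probability at least $1/8$ the path above exists and both rectangles have vertical black crossings. If the path ends on a vertical side of $Q_n$, it meets the corresponding crossing, and we reroute it to the bottom of $Q_n$.

We obtain a path from the top or bottom side with $\operatorname{Re}z\le-a$ to the top or bottom side with $\operatorname{Re}z\ge a$. One of these four types has probability at least $1/32$.

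If that type is bottom–bottom or top–top, we are done by reflection. Otherwise both diagonal types have probability at least $1/32$. Two paths of opposite diagonal types intersect, and their union contains an arch. FKG completes the proof. ∎

**Lemma 8.** There is an absolute constant $q>0$ such that $\mathbb P(O(n))\ge q$ whenever $\alpha_n\le4\alpha_m$ for some $m\le n/2$.

*Proof.* Put $a=\alpha_m-1$, so that $8a\ge4\alpha_m$. If the base intervals of two arches overlap, then either one interval contains the other or the arches intersect.

It follows that the translates of $U(a,m)$ by $(ja,0)$, for $|j|\le7$, together produce an arch over $[-4\alpha_m,4\alpha_m]$ inside $[-19m,19m]\times[0,\sqrt3m]$. Call this a *wide arch*. By Lemma 7 and FKG, it exists with probability at least $2^{-150}$.

Set $h_k=k\sqrt3(n-m)$. For $0\le k\le350$, require:

- a *long path*, realising the translate of $I(\alpha_n,n)$ by $(0,h_k)$;
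- a *short path*, realising the translate of $I(\alpha_m,m)$ by $(0,h_k)$;
- in the strip $h_k\le\operatorname{Im}z\le h_k+\sqrt3m$, a wide arch on the bottom line and a reflected wide arch on the top line.

The $k$th short path meets both arches of its strip. The $k$th long path starts under the bottom arch and crosses the strip, so it meets that arch. For $k\ge1$, the $(k-1)$st long path crosses the strip and ends on its top line between the feet of the top arch, so it meets that arch.

The union of all these paths is therefore connected. It lies in $\{|\operatorname{Re}z|\le10n\}$ and runs from height $0$ to a height above $300n$, so $V(n)$ occurs. We have used a bounded number of increasing events, each with probability bounded below. Now apply FKG and (3). ∎

### Good scales have bounded gaps

Let $M_j=\max_{0\le i\le j}\alpha_{2^i}$. Call $j\ge1$, and the scale $2^j$, *good* if $\alpha_{2^j}\le4M_{j-1}$. By Lemma 8,
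$$\mathbb P(O(2^j))\ge q\qquad\text{for every good }j.\tag{5}$$
If $j$ is not good, then $M_j>4M_{j-1}$. Since $M_j\le2^{j+1}$, there are infinitely many good indices.

**Lemma 9.** The gaps between consecutive good indices are bounded.

*Proof.* We first find a constant $D$ such that $M_{j+D}\ge2^j$ for every sufficiently large good $j$. Put $m=2^j$, and suppose that $M_{j+D}<m$.

Let $n=2^i$ with $j+7\le i\le j+D$. Stack $174$ vertical translates of $I(\alpha_n,n)$, and place a translate of $O(m)$ around each junction $(0,k\sqrt3n)$. Since $\alpha_n<m$ and $110m<n$, each circuit meets both adjacent paths. So $V(n)$ occurs. By FKG, (5) and (3), we get $\mathbb P(O(n))\ge q'$, where $q'>0$ does not depend on $j$ or $D$.

Apply (4), with the colours exchanged, to the indices $i=j+7,j+10,\dots$ that do not exceed $j+D-7$. Put $n_*=2^{j+D}$. Choose $D$ large in terms of $q'$, and let $j$ be large. Then, with probability greater than $1/2$, there is a white circuit in $\{20m\le|z|\le n_*\}$.

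Since $\alpha_{n_*}<m$, such a circuit excludes $I(\alpha_{n_*},n_*)$. That event has probability at least $1/2$, a contradiction. Thus $M_{j+D}\ge2^j$.

If none of the $\ell$ indices following $j+D$ is good, then
$$4^\ell2^j\le M_{j+D+\ell}\le2^{j+D+\ell+1}.$$
Hence $\ell\le D+1$. ∎

### Proof of Theorem 1(b)

For a small constant $c'>0$, Lemma 9 gives at least $c\log n$ good scales in $[\sqrt n,c'n]$ with successive ratios at least $8$, provided $n$ is large. A white circuit at any of these scales blocks all plus paths from $o$ to distance $n$. By (4) and (5), $\theta_n(1/2)\le Cn^{-\eta}$ for some $\eta\in(0,1]$.

For the lower bound, recall that the rhombus above has a vertical black crossing with probability at least $1/2$. By (G), one of the $O(n)$ sites meeting its bottom side is then joined to distance $n$ by a plus path. Hence $\theta_n(1/2)\ge c/n$.

Finally, take a rectangle with side lengths in $[n,\lambda n]$, where $n$ is large. Choose a good scale $m\in[cn,n/1000]$. Require a translate of $O(m)$ around every vertex of $m\mathbb T$ within distance $m$ of the rectangle. The number of these events is bounded in terms of $\lambda$, so by FKG they all occur with probability at least some $c_\lambda>0$.

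On this event the rectangle contains no white path of diameter at least $n$. By duality, it has black crossings in both directions. Exchanging the colours shows that, with probability at least $c_\lambda$, it has no black crossing. ∎

## 6. Exponential decay: proof of Theorem 1(a)

We use the inequality of O'Donnell, Saks, Schramm and Servedio [OSSS], in the form stated in [DRT, §2.3]. Let $f$ be a $\{0,1\}$-valued function of countably many i.i.d. coordinates with values in any probability space. Suppose that an algorithm reveals coordinates one at a time and almost surely determines $f$ in finitely many steps. Then
$$\operatorname{Var}f\le\sum_z\mathbb P(z\text{ is revealed})\operatorname{Inf}_z(f),\tag{6}$$
where $\operatorname{Inf}_z(f)$ is the probability that resampling coordinate $z$ changes $f$.

Fix $p\in[1/4,1/2]$ and $n\ge1$. Our coordinates are the data at the sites, and $f$ is the indicator of the event defining $\theta_n(p)$.

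### Influences

We must control the influence of a clock by that of initial spins. A comparison of this kind was made at finite times in [AlB]. Frozen hexagons give one at $t=\infty$.

Call a site *pivotal* if changing its initial spin changes $f$. Let $h$ be the block containing $z$, with blocks as in Section 3. Let $f_h^+$ and $f_h^-$ be the values of $f$ when $h$ is initially all plus and all minus, respectively.

In both cases $h$ never changes, so $f_h^\pm$ do not depend on any data in $h$, including the clocks. By monotonicity, $f_h^-\le f\le f_h^+$ both before and after the data at $z$ are resampled. Changing the six initial spins of $h$ one at a time gives
$$\operatorname{Inf}_z(f)\le\mathbb P_p(f_h^+\ne f_h^-)\le4^5\sum_{y\in h}\mathbb P_p(y\text{ is pivotal}).$$
Here we used that any prescribed values of the other five spins have probability at least $4^{-5}$.

The function $\theta_n$ is non-decreasing. Raise the density on a finite set only, apply Russo's formula, and let the set increase. This shows that $\theta_n'(p)\ge\sum_y\mathbb P_p(y\text{ is pivotal})$ wherever the derivative exists. Therefore
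$$\sum_z\operatorname{Inf}_z(f)\le C\theta_n'(p)\qquad\text{for a.e. }p\in[1/4,1/2].\tag{7}$$

### Revealments

To *evaluate* a site $x$, reveal the data in successive balls around $x$ up to radius $\rho_x$. By Corollary 6, this determines $\sigma_\infty(x)$.

For $1\le k\le n$, algorithm $\mathcal A_k$ first evaluates all sites at distance $k$ from $o$. It then repeatedly evaluates the sites of $\Lambda_n$ adjacent to plus sites already evaluated. It determines $f$, because every path from $o$ to distance $n$ passes through distance $k$.

Let $e_k(x)$ be the probability that $\mathcal A_k$ evaluates $x\in\Lambda_n$. If $x$ is evaluated, then either $d(o,x)=k$, or a plus path joins a neighbour of $x$ to a site at distance $k$ from $o$. Hence
$$e_k(x)\le3\,\theta_{(|d(o,x)-k|-1)^+}(p).$$
Put $S_n(p)=\sum_{j=0}^n\theta_j(p)^{1/2}$. Then $\sum_{k=1}^n e_k(x)^{1/2}\le CS_n(p)$.

A coordinate $z$ is revealed only if some evaluated site $x$ has $\rho_x\ge d(x,z)$. By Cauchy–Schwarz and Corollary 6,
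$$\sum_{k=1}^n\mathbb P_p(\mathcal A_k\text{ reveals }z)\le\sum_{x\in\Lambda_n}\mathbb P_p\big(\rho_x\ge d(x,z)\big)^{1/2}\sum_{k=1}^ne_k(x)^{1/2}\le CS_n(p).\tag{8}$$

### Integration

For $p\le1/2$, we have $1-\theta_n(p)\ge\mathbb P_p(\sigma_\infty(o)=-)\ge1/2$. Average (6) over $k$ and use (7) and (8). This gives
$$(\log\theta_n)'(p)\ge\frac{cn}{S_n(p)}\qquad\text{for a.e. }p\in[1/4,1/2].$$
Both $\log\theta_n$ and $S_n$ are non-decreasing in $p$. Hence, for $1/4\le p<p'\le1/2$,
$$\theta_n(p)\le\exp\Big(-\frac{c(p'-p)n}{S_n(p')}\Big).\tag{9}$$

Let $0<\delta\le1/4$. Theorem 1(b) gives $S_n(1/2)\le Cn^{1-\eta/2}$. So (9) yields
$$\theta_n(\tfrac12-\tfrac\delta2)\le\exp(-c\delta n^{\eta/2}).$$
Summing square roots, we get $S_n(\frac12-\frac\delta2)\le C\delta^{-2/\eta}$ for every $n$. A second application of (9) gives
$$\theta_n(\tfrac12-\delta)\le\exp(-c\delta^{1+2/\eta}n).$$
This is Theorem 1(a) with $\kappa=1+2/\eta$. The case $p<1/4$ follows by monotonicity. ∎

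## 7. The supercritical phase and finite times

Let $p=\frac12+\delta$ with $\delta>0$. Let $W_L$ be the event that $\sigma_\infty$ has a white path of diameter at least $L$ in the disc of radius $10L$ about the origin. By (G), spin reversal and Theorem 1(a),
$$\mathbb P_p(W_L)\le CL^2e^{-c\delta^\kappa L}\le CL^2e^{-c\sqrt L}\qquad\text{for }L\ge\delta^{-2\kappa}.\tag{10}$$
If $W_L$ fails, then by duality every rectangle in that disc with both sides at least $L$ has black crossings in both directions.

### Proof of Theorem 1(c)

Suppose that $W_{2^k}$ fails for all $k\ge k_0$. For these $k$, take horizontal black crossings of $[0,2^{k+1}]\times[0,2^k]$ when $k$ is even, and vertical black crossings of $[0,2^k]\times[0,2^{k+1}]$ when $k$ is odd. Consecutive crossings intersect. By (G), an infinite plus cluster meets $[0,2^{k_0}]^2$.

By (10) and the Borel–Cantelli lemma, such a $k_0$ exists almost surely. For all $k\ge k_0$, four rectangle crossings also produce a black circuit in $[-2^{k+1},2^{k+1}]^2\setminus(-2^k,2^k)^2$. Any two infinite plus clusters meet a common such circuit, so they coincide by (G).

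By (10), we can choose a deterministic $k_0$ with $2^{k_0}\le C\delta^{-2\kappa}$ and $\sum_{k\ge k_0}\mathbb P_p(W_{2^k})\le1/2$. A union bound over the sites meeting $[0,2^{k_0}]^2$ then gives $\theta(p)\ge c\delta^{4\kappa}$.

For the upper bound, apply (2) with $F=\Lambda_n$ and $R=n$. The data in $\Lambda_{2n}$ at densities $p$ and $1/2$ can be coupled to agree except with probability $Cn^2\delta$. Therefore
$$\theta(p)\le\theta_n(p)\le\theta_n(1/2)+Cn^2\delta+Cn^2e^{-cn}.$$
Taking $n=\lceil\delta^{-1/3}\rceil$ gives $\theta(p)\le C\delta^{\eta/3}$. ∎

### Proof of Theorem 2

By [CNS, Proposition 2.1], $\sigma_t$ almost surely has no infinite cluster at $p=1/2$. This gives the lower bound.

For the upper bound, we use a finite-size criterion in the spirit of [AB], with constants independent of time. It suffices to treat large $t$. Let $c_0$ be the constant in the flip bound of Theorem 3, and set
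$$L=\lceil e^{c_0t/4}\rceil\ge25t,\qquad\delta=L^{-1/(2\kappa)},\qquad p=\tfrac12+\delta.$$
Call a point $v$ of the grid $L\mathbb Z\times\sqrt3L\mathbb Z$ *open* if the following hold.

1. There is no backward chain of length $L$ from $(x,t)$ for any site $x$ within Euclidean distance $10L$ of $v$.
2. No vertex of $\mathbb T$ within distance $9L$ of $v$ is tangled at time $t$.
3. In $\sigma_t$, there is a horizontal black crossing of $v+[0,2L]\times[0,\sqrt3L]$ and a vertical black crossing of $v+[0,L]\times[0,2\sqrt3L]$.

By condition 1, whether $v$ is open is determined by the data within distance $12L$ of $v$. The range of dependence, measured in grid steps, is thus bounded independently of $t$.

Conditions 2 and 3 hold if $\sigma_t=\sigma_\infty$ within distance $10L$ of $v$ and the translate of $W_L$ by $v$ fails. By (1), Theorem 3 and (10),
$$\mathbb P_p(v\text{ is not open})\le CL^2\big(e^{-L}+e^{-c_0t}+e^{-c\sqrt L}\big),$$
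which tends to $0$ as $t\to\infty$.

A site percolation on $\mathbb Z^2$ with a fixed range of dependence percolates once its marginals are sufficiently close to one [LSS]. So, for large $t$, there is an infinite path of open grid points.

The two crossings of an open point intersect, and their union meets the corresponding union for each open grid neighbour. We obtain an unbounded connected union of black paths containing no tangled vertex. By (G), $\sigma_t$ has an infinite plus cluster. Therefore
$$p_c(t)\le\tfrac12+L^{-1/(2\kappa)}\le\tfrac12+e^{-c_0t/(8\kappa)}$$
for all large $t$. ∎

## References

[AiB] M. Aizenman and D. J. Barsky, Sharpness of the phase transition in percolation models, *Comm. Math. Phys.* 108 (1987).

[AABT] C. Alves, G. Amir, R. Baldasso and A. Teixeira, Percolation phase transition on planar spin systems, arXiv:2105.13314.

[AlB] C. Alves and R. Baldasso, Sharp threshold for two-dimensional majority dynamics percolation, arXiv:1912.06524.

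[AB] G. Amir and R. Baldasso, Percolation in majority dynamics, *Electron. J. Probab.* 25 (2020).

[CN] F. Camia and C. M. Newman, The percolation transition in the zero-temperature Domany model, arXiv:math/0308124.

[CNS] F. Camia, C. M. Newman and V. Sidoravicius, Approach to fixation for zero-temperature stochastic Ising models on the hexagonal lattice, in *In and Out of Equilibrium* (2002), 163–183; arXiv:math/0111170.

[DRT] H. Duminil-Copin, A. Raoufi and V. Tassion, Exponential decay of connection probabilities for subcritical Voronoi percolation in $\mathbb R^d$, arXiv:1705.07978.

[H] T. E. Harris, A correlation inequality for Markov processes in partially ordered state spaces, *Ann. Probab.* 5 (1977).

[HN] C. D. Howard and C. M. Newman, The percolation transition for the zero-temperature stochastic Ising model on the hexagonal lattice, *J. Stat. Phys.* 111 (2003).

[KST] L. Köhler-Schindler and V. Tassion, Crossing probabilities for planar percolation, arXiv:2011.04618.

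[LSS] T. M. Liggett, R. H. Schonmann and A. M. Stacey, Domination by product measures, *Ann. Probab.* 25 (1997).

[NNS] S. Nanda, C. M. Newman and D. L. Stein, Dynamics of Ising spin systems at zero temperature, *Amer. Math. Soc. Transl. Ser. 2* 198 (2000).

[NS] C. M. Newman and D. L. Stein, Blocking and persistence in the zero-temperature dynamics of homogeneous and disordered Ising models, *Phys. Rev. Lett.* 82 (1999); arXiv:cond-mat/9904208.

[OSSS] R. O'Donnell, M. Saks, O. Schramm and R. Servedio, Every decision tree has an influential variable, *Proc. FOCS* (2005).

[T] V. Tassion, Crossing probabilities for Voronoi percolation, *Ann. Probab.* 44 (2016).
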